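# On the Neumann Problem for Hessian Equations in Nonconvex Domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Neumann problem for the $k$-Hessian equation in strictly $(k-1)$-convex domains of $\mathbb R^n$, which need not be convex. We prove that a smooth solution exists exactly when the ergodic constant in the boundary condition is strictly larger than that of the degenerate equation. This always holds for constant Neumann data, and it holds for all data when $k=2$. It can fail when $3\le k\le n-2$.

## 1. Introduction

This paper deals with the classical solvability of

$$F(D^2u)=f\quad\text{in }\Omega,\tag{1}$$
$$u_\nu=\varphi+\mu\quad\text{on }\partial\Omega,\tag{2}$$

where $\Omega\subset\mathbb R^n$ is a smooth bounded domain with outward unit normal $\nu$. Here $F=\sigma_k^{1/k}$ with $2\le k\le n$, and $\sigma_k$ is the $k$-th elementary symmetric function of the eigenvalues. The functions $f>0$ and $\varphi$ are given. The unknowns are the function $u$ and the constant $\mu$.

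We write $\Gamma_k$ for the cone of vectors, or of symmetric matrices, on which $\sigma_1,\dots,\sigma_k$ are positive. A function $u\in C^2(\overline\Omega)$ is *admissible* if $D^2u\in\Gamma_k$ on $\overline\Omega$.

To explain the question, we begin with the Dirichlet problem. Caffarelli, Nirenberg & Spruck [2] solved it when $\Omega$ is *strictly $(k-1)$-convex*, that is, when the principal curvatures of $\partial\Omega$ lie in $\Gamma_{k-1}$. For $k<n$ this is much weaker than convexity. For $k=2$ it only asks for positive mean curvature.

The Neumann theory has needed more. Lions, Trudinger & Urbas [10] treated $k=n$ in uniformly convex domains. Trudinger [17] treated balls and conjectured solvability in uniformly convex domains for every $k$. Ma & Qiu [11] proved this for the condition $u_\nu+u=\varphi$, and Qiu & Xia [14] then solved (1)–(2) in the same domains. For $u_\nu+u=\varphi$, Chen & Zhang [3] allow domains that are convex and strictly $(k-1)$-convex. Jiang & Trudinger [8] reach nonconvex domains under a strong monotonicity assumption, or for equations with a strictly regular augmenting term. Problem (1)–(2) has neither property.

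To our knowledge, it has remained open whether strict $(k-1)$-convexity is enough for (1)–(2), even when $k=2$ and $\varphi=0$. Convexity enters the known proofs twice. It gives a gradient bound that does not involve $\sup|u|$, and it gives a favourable sign when the boundary condition is differentiated twice.

We replace both uses by an idea of Barles & Da Lio [1]. They regard the constant in a Neumann condition as a *boundary ergodic cost*, which depends monotonically on the right-hand side of the equation. They bound the oscillation of solutions by dividing by the sup norm and showing that the limit is constant. This needs no convexity, and it removes the first difficulty.

The cost itself removes the second. We define it, as a number $\mu(f,\varphi)$, whether or not a smooth solution exists. If lowering $f$ to $0$ lowers the cost strictly, then some admissible function has a strictly smaller normal derivative than $u$. That function compensates for negative curvature of any size.

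Our results, all in strictly $(k-1)$-convex domains, are the following.

- For every $k$, problem (1)–(2) has a smooth admissible solution if and only if $\mu(f,\varphi)>\mu(0,\varphi)$. In particular it has one whenever $\varphi$ is constant.
- For $k=2$ it has one for all data, in every dimension. The same holds for the condition $u_\nu+\alpha u=\varphi$ with any $\alpha>0$.
- For $3\le k\le n-2$, both problems can fail to have a classical solution, even with analytic data.

Thus solvability for all data is decided except when $k=n-1\ge3$. In that case the criterion applies, but we do not know whether it can fail.

Several tools come from earlier work. The corrected Hessian used below is that of [10], and the treatment of third derivatives adapts Chou & Wang [4]. The barrier for $u_{\nu\nu}$ is a variant of the one in [11]. Our criterion is a boundary analogue of the subsolution and slope conditions of B. Guan [5], Székelyhidi [16] and Guo & Song [7]. The counterexample starts from Pogorelov's singular function, which Urbas used for Hessian equations [19] and for oblique Monge–Ampère problems [20].

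Section 2 proves the criterion and Section 3 treats $k=2$. Section 4 describes how solvability depends on the size of $f$ and gives the counterexample. The derivative estimates, and the statements of the results we quote, are in the Appendix.

## 2. The case of a general order $k$

We work under two assumptions.

**(O)** $\Omega$ is bounded and connected, $\partial\Omega$ is $C^\infty$, and its principal curvatures lie in $\Gamma_{k-1}$ at every point. The curvatures of a ball are counted as positive.

**(D)** $f,\varphi\in C^\infty(\overline\Omega)$ and $f>0$ on $\overline\Omega$.

We fix $d\in C^\infty(\overline\Omega)$ equal to the distance to $\partial\Omega$ near $\partial\Omega$, and extend the normal by $\nu=-Dd$.

For continuous $f\ge0$, define the boundary ergodic cost by

$$\mu(f,\varphi)=\inf\Big\{\max_{\partial\Omega}(v_\nu-\varphi):\ v\text{ admissible},\ F(D^2v)\ge f\Big\}.$$

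Large multiples of $|x|^2$ are competitors. When $f=0$, so are all positive multiples. Maclaurin's inequality gives $\Delta v\ge c_0F(D^2v)$ with $c_0=n\binom nk^{-1/k}$. Therefore

$$|\partial\Omega|\,\mu(f,\varphi)\ge c_0\int_\Omega f-\int_{\partial\Omega}\varphi,\qquad \mu(0,\varphi)\le-\min_{\partial\Omega}\varphi.\tag{3}$$

The cost is thus finite. It is nondecreasing in $f$ and $1$-Lipschitz in $\varphi$ for the sup norm. It is convex in $f$, because $\Gamma_k$ is convex and $F$ is concave on it. In particular $t\mapsto\mu(tf,\varphi)$ is continuous at $t=1$. With monotonicity, this shows that the cost is continuous under uniform convergence at every pair with $f>0$.

**Theorem 2.1.** *Assume **(O)** and **(D)**. There exist $\mu\in\mathbb R$ and an admissible $u\in C^\infty(\overline\Omega)$ solving (1)–(2) if and only if*

$$\mu(f,\varphi)>\mu(0,\varphi).\tag{4}$$

*In that case $\mu=\mu(f,\varphi)$, and $u$ is unique up to an additive constant.*

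**Proof.** For later use we consider a slightly more general problem. Fix $x_0\in\Omega$ and $\alpha\ge0$, and look for $(u,\mu)$ with

$$F(D^2u)=f\ \text{ in }\Omega,\qquad u_\nu+\alpha u=\varphi+\mu\ \text{ on }\partial\Omega,\qquad u(x_0)=0.\tag{5}$$

Let $\mathcal S_\alpha$ be the set of pairs satisfying **(D)** for which (5) has a smooth admissible solution. It is nonempty, since we may choose $u$ first. We give the data the $C^\infty$ topology, and write $L=F^{ij}(D^2u)\partial_{ij}$ for the linearized operator.

**1.** *The set $\mathcal S_\alpha$ is open.* For $0<\beta<1$, the linearization

$$(v,m)\mapsto(Lv,\ v_\nu+\alpha v-m)$$

maps $\{v\in C^{2,\beta}(\overline\Omega):v(x_0)=0\}\times\mathbb R$ to $C^\beta(\overline\Omega)\times C^{1,\beta}(\partial\Omega)$. It is Fredholm of index zero.

Let $(v,m)$ be in its kernel. If $v$ were not constant, Hopf's lemma at its extrema would give $\alpha\max v<m<\alpha\min v$, which is impossible. Hence $v=0$ and $m=0$. The implicit function theorem and elliptic regularity give the claim.

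**2.** *Uniqueness, and necessity of (4).* Let $(u,\mu)$ solve (1)–(2), and let $v$ be admissible with $F(D^2v)\ge f$. By concavity, $L(v-u)\ge0$. So either $v-u$ is constant, or $v_\nu>\varphi+\mu$ at some boundary point. This proves that $\mu=\mu(f,\varphi)$ and that $u$ is unique up to a constant.

By Step 1, the data $(tf,\varphi)$ have a solution $(u',\mu')$ for some $t\in(0,1)$. The function $u-u'$ is not constant, so the same alternative gives $\mu>\mu'$. Since $\mu'=\mu(tf,\varphi)\ge\mu(0,\varphi)$, inequality (4) follows.

**3.** *For bounded data, solutions of (5) are bounded in $C^1(\overline\Omega)\times\mathbb R$.* The subharmonic function $u$ has its maximum on $\partial\Omega$, and $u_\nu\ge0$ there. Hence $\mu-\alpha u\ge-\|\varphi\|_\infty$ on $\overline\Omega$.

Choose $K$ with $F(2KI)>\max f$. Then $u-K|x|^2$ has its minimum at a boundary point $x_1$. There $u_\nu(x_1)\le C$, and $u\ge u(x_1)-C$ everywhere. Thus $\mu-\alpha u\le C$ on $\overline\Omega$. Evaluating at $x_0$ and on the boundary, we get

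$$|\mu|\le C,\qquad |u_\nu|\le C\ \text{ on }\partial\Omega.$$

We now need a gradient estimate that does not degenerate as $f\to0$.

**Lemma 2.1.** *Let $u\in C^\infty(\overline\Omega)$ be admissible, with $F(D^2u)=f$ and $|u|\le1$ in $\Omega$, and $u_\nu+\alpha u=\varphi$ on $\partial\Omega$. Then $|Du|\le C$, where $C$ depends only on $\Omega$, $k$ and upper bounds for $\alpha$, $\|f\|_{C^1}$ and $\|\varphi\|_{C^2}$.*

The proof is in the Appendix. Following [1], suppose that $M=\|u\|_\infty\to\infty$ along a sequence, and put $w=u/M$. Since $F$ is homogeneous of degree one, Lemma 2.1 shows that these functions are equi-Lipschitz. Moreover

$$\int_\Omega|Dw|^2=\int_{\partial\Omega}(1+w)w_\nu-\int_\Omega(1+w)\Delta w\le\frac CM.$$

A subsequence therefore converges uniformly to a constant. This contradicts $w(x_0)=0$ and $\|w\|_\infty=1$. So $u$ is bounded, and Lemma 2.1 bounds $Du$.

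**4.** *The set $\mathcal S_0$ is closed among the pairs satisfying (4).* The main estimate, also proved in the Appendix, is the following.

**Lemma 2.2.** *Assume **(O)**. Let $u\in C^\infty(\overline\Omega)$ be admissible, with $F(D^2u)=f$ in $\Omega$ and $u_\nu+\alpha u=\varphi$ on $\partial\Omega$. Suppose there are $\underline u\in C^2(\overline\Omega)$, $\theta>0$ and a compact, possibly empty, set $E\subset\Omega$ such that*

$$D^2\underline u-\theta I\in\Gamma_k\ \text{ on }\overline\Omega\setminus E,\qquad \underline u_\nu\le u_\nu-\theta\ \text{ on }\partial\Omega.$$

*Then $|D^2u|\le C$ on $\overline\Omega$. The constant depends only on $\Omega$, $k$, $\theta$ and upper bounds for $\alpha$, $\|u\|_{C^1}$, $\|\underline u\|_{C^1}$, $\|f\|_{C^2}$, $\|\varphi\|_{C^3}$ and $\sup_E|D^2u|$.*

Let $(f_j,\varphi_j)\in\mathcal S_0$, with solutions $(u_j,\mu_j)$, converge to a pair satisfying **(D)** and (4). By Step 2 and continuity of the cost, $\mu_j\to\mu(f,\varphi)$. By (4), there is an admissible $\underline u$ with

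$$\underline u_\nu<\varphi+\mu(f,\varphi)\quad\text{on }\partial\Omega.$$

For large $j$, Lemma 2.2 applies to $u_j$ with this $\underline u$, a fixed $\theta$ and $E=\emptyset$. So $(u_j)$ is bounded in $C^2(\overline\Omega)$. By **(R1)** of the Appendix, a subsequence converges to a smooth admissible solution.

**5.** *The pairs satisfying (4) form a path connected set.* Take two such pairs. Multiplying $f$ by $t\ge1$ preserves (4). By (3), once both right-hand sides have been multiplied by a large $t$, the whole segment between the two new pairs satisfies (4).

The set $\mathcal S_0$ is a nonempty, open and closed subset of this connected set. Hence the two sets coincide. $\square$

Combining the theorem with (3) gives an explicit sufficient condition.

**Corollary 2.1.** *Under **(O)** and **(D)**, problem (1)–(2) has a smooth admissible solution if*

$$c_0\int_\Omega f>\int_{\partial\Omega}\Big(\varphi-\min_{\partial\Omega}\varphi\Big).$$

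*In particular, if $\varphi$ is constant, it has one for every $f>0$.*

## 3. The case $k=2$

Here **(O)** says that the mean curvature $H=\operatorname{div}\nu$ is positive on $\partial\Omega$. No further condition on the data is needed.

**Theorem 3.1.** *Let $k=2$ and $n\ge2$, and assume **(O)** and **(D)**. There is a unique $\mu$ for which (1)–(2) has an admissible solution in $C^\infty(\overline\Omega)$, and this solution is unique up to a constant. For every $\alpha>0$, equation (1) also has a unique smooth admissible solution with $u_\nu+\alpha u=\varphi$ on $\partial\Omega$.*

**Proof.** For $\alpha>0$, subtracting $\mu/\alpha$ from a solution of (5) gives a solution of the second problem. Its uniqueness follows from the maximum principle.

The data satisfying **(D)** form a convex set, in which $\mathcal S_\alpha$ is open and nonempty. It is therefore enough to show that $\mathcal S_\alpha$ is closed in it, for each $\alpha\ge0$.

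Let $(u_j,\mu_j)$ solve (5) for data converging to a pair that satisfies **(D)**. By Step 3 above, the $u_j$ are bounded in $C^1$. Along a subsequence, $(u_j)_\nu=\varphi_j+\mu_j-\alpha u_j$ converges uniformly on $\partial\Omega$ to a continuous function $\psi_\infty$.

**1.** *On each component $\Sigma$ of $\partial\Omega$ we have $\int_\Sigma H\psi_\infty>0$.* We drop the index $j$. Let $\Sigma_t$, $0\le t\le d_0$, be the inner parallel hypersurfaces, with $d_0$ so small that $H\ge c>0$ on them. Put $q=\Delta u-u_{\nu\nu}>0$. Then

$$2f^2=(\Delta u)^2-|D^2u|^2\le(\Delta u)^2-u_{\nu\nu}^2\le2q\,\Delta u.\tag{6}$$

Since $q=\Delta_{\Sigma_t}u+Hu_\nu$, we have

$$p(t):=\int_{\Sigma_t}Hu_\nu=\int_{\Sigma_t}q>0.$$

The divergence theorem, (6) and the Cauchy–Schwarz inequality give

$$-p'(t)=\int_{\Sigma_t}\big(H\Delta u+DH\cdot Du\big)\ge\frac c{p(t)}-C,$$

with $c,C>0$ independent of $j$.

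If $p(0)\le c/(2C)$, then $p$ decreases and $(p^2)'\le-c$ on $[0,d_0]$. This forces $p(0)^2\ge cd_0$. In either case $p(0)$ has a positive lower bound independent of $j$, which proves the claim.

**2.** *Construction of $\underline u$.* Choose a smooth $\psi_0<\psi_\infty$ on $\partial\Omega$ with $\int_\Sigma H\psi_0>0$ on each component. On each component solve

$$\Delta_\Sigma w+H\psi_0=\frac1{|\Sigma|}\int_\Sigma H\psi_0.$$

Extend $w$ smoothly to $\overline\Omega$ with $w_\nu=\psi_0$. The tangential trace of $D^2w$ is then positive on $\partial\Omega$.

Set $\underline u=w+Kd^2$. On $\partial\Omega$, the added term increases $\sigma_1$ by $2K$, and increases $\sigma_2$ by $2K$ times that trace. For large $K$ we thus have $D^2\underline u\in\Gamma_2$ on $\partial\Omega$.

Consequently, for large $j$, the hypotheses of Lemma 2.2 hold with a fixed $\theta$ and a fixed compact set $E\subset\Omega$.

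**3.** It remains to bound $D^2u_j$ on $E$. We use the following interior estimate, after translation and scaling.

**Lemma 3.1.** *Let $k=2$, and let $u\in C^\infty(\overline B_1)$ be admissible with $F(D^2u)=f$. Then $|D^2u(0)|\le C$, where $C$ depends only on $n$ and upper bounds for $\|u\|_{C^1}$, $\|f\|_{C^2}$ and $1/\min f$.*

Lemma 2.2 now bounds $(u_j)$ in $C^2(\overline\Omega)$, and **(R1)** completes the proof. $\square$

**Remark 3.1.** Interior estimates for $\sigma_2$ go back to Heinz for $n=2$, to Warren & Yuan [21] and Qiu [13] for $n=3$, and to Shankar & Yuan [15] for $n=4$. The Appendix proves Lemma 3.1 in every dimension. Like Mooney [12], we reduce it to the Pogorelov-type estimate of [4]. The barrier is built from the test function of P. Guan & Qiu [6], also used in [13, 15]. The estimate in all dimensions, and the idea of propagating the separation between two solutions, may already appear in recent preprints. We claim no priority for this lemma.

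## 4. Dependence on the right-hand side and nonexistence

Theorem 2.1 shows that solvability is governed by a single threshold.

**Corollary 4.1.** *Under **(O)** and **(D)**, there is $t_*\in[0,\infty)$ such that, for $t>0$, the data $(tf,\varphi)$ admit a smooth admissible solution of (1)–(2) exactly when $t>t_*$. If $k=2$, or if $\varphi$ is constant, then $t_*=0$.*

**Proof.** The function $t\mapsto\mu(tf,\varphi)$ is convex and nondecreasing on $[0,\infty)$, and it tends to infinity by (3). So it is constant on some interval $[0,t_*]$ and strictly increasing afterwards. Apply Theorem 2.1, Corollary 2.1 and Theorem 3.1. $\square$

The threshold can be positive.

**Theorem 4.1.** *Let $3\le k\le n-2$. There are a domain $\Omega$ with analytic boundary satisfying **(O)**, a quadratic polynomial $\varphi$ and $\alpha_0>0$ with the following property. For $0\le\alpha\le\alpha_0$ and $\mu\in\mathbb R$, no function $u\in C^2(\Omega)\cap C^1(\overline\Omega)$ satisfies*

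$$D^2u\in\Gamma_k\ \text{ and }\ F(D^2u)\le1\ \text{ in }\Omega,\qquad u_\nu+\alpha u=\varphi+\mu\ \text{ on }\partial\Omega.$$

A dilation gives such an example for any prescribed $\alpha>0$. For these $k$, the theorems of [11] and [14] therefore do not extend to all strictly $(k-1)$-convex domains.

**Proof.** We use twice the standard fact that the restriction to a hyperplane of a quadratic form in $\Gamma_k$ lies in $\Gamma_{k-1}$.

**1.** *The domain.* Write $x=(y,s,z)\in\mathbb R^2\times\mathbb R^{k-3}\times\mathbb R^{n-k+1}$ and $r=|y|$. Let $\Omega=\{\varrho<0\}$, where

$$\varrho=\varepsilon^{-2}(|s|^2+|z|^2)-g(r),\qquad g(r)=(1-r^2)(1+3r^2).$$

This set is bounded and connected, and $D\varrho\ne0$ on its boundary.

As $\varepsilon\to0$, the matrix $\frac{\varepsilon^2}2D^2\varrho$ tends to $\operatorname{diag}(0,0,1,\dots,1)$, uniformly for $r\le1$. The limit lies in $\Gamma_k$ because $k\le n-2$. The second fundamental form of $\partial\Omega$ is the restriction of $D^2\varrho/|D\varrho|$ to the tangent space. Hence **(O)** holds for small $\varepsilon$.

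**2.** *A singular subsolution.* Let

$$w=(1+z_1^2)\,r^{4/3}+\tfrac12|s|^2\in C^1(\overline\Omega).$$

On $\overline\Omega$ we have $z_1^2\le\varepsilon^2g(r)\le\frac43\varepsilon^2$. Fix $\varepsilon$ small. At points with $y\ne0$, the matrix $D^2w$ is then nonnegative of rank $k$, and

$$\sigma_k(D^2w)=\tfrac{32}{27}(1+z_1^2)(1-7z_1^2)>1.$$

At boundary points with $3r^2\le1$,

$$D\varrho\cdot Dw\le\Big[4g(r)-\tfrac{16}3(1-3r^2)\Big]r^{4/3}+2\varepsilon^{-2}|s|^2.$$

The bracket equals $-4/3$ at $r=0$. Hence $w_\nu\le-cr^{4/3}+C|s|^2$ for small $r$. Taking $\alpha_0$ small and $K$ large, we obtain

$$w_\nu+\alpha w\le\varphi:=K(|y|^2+|s|^2)\quad\text{on }\partial\Omega,\qquad0\le\alpha\le\alpha_0.$$

**3.** *The contradiction.* Suppose that $u$ exists, and put $m=\max_{\overline\Omega}(w-u)$.

At an interior maximum point with $y\ne0$, we would have $D^2u\ge D^2w$, and so $F(D^2u)>1$. An interior maximum point with $y=0$ is also impossible, since no $C^2$ function touches $|y|^{4/3}$ from above at the origin. The maximum is thus attained on $\partial\Omega$, at a point where $(w-u)_\nu\ge0$. The boundary conditions give $\alpha m\le-\mu$.

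Consider the $(n-k+1)$-dimensional disc $\mathcal D=\{y=0,\ s=0,\ |z|<\varepsilon\}$. On its rim, $\nu=z/|z|$ and $w=\varphi=0$. Hence

$$u_\nu=\mu-\alpha u\le\mu+\alpha m\le0\quad\text{on }\partial\mathcal D.$$

On the other hand, restricting $D^2u$ to a hyperplane $k-1$ times shows that $\Delta_zu>0$ on $\mathcal D$. Thus $\int_{\partial\mathcal D}u_\nu>0$, a contradiction. $\square$

## 5. Appendix

### 5.1 Properties of the linearized operator

At the point under consideration, we choose axes in which $D^2u$ is diagonal, with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. Then $F^{ij}$ is diagonal, with entries

$$F_i=\tfrac1kf^{1-k}\sigma_{k-1}(\lambda|i),\qquad0<F_1\le\dots\le F_n,$$

where $(\lambda|i)$ is $\lambda$ with its $i$-th entry removed. Put $\mathcal F=\sum F_i$ and $\mathcal Q=\sum F_i\lambda_i^2$.

**(a)** We have $Lu=f$ and $Lu_j=f_j$. Concavity and homogeneity give $F^{ij}N_{ij}\ge F(N)$ for $N\in\Gamma_k$. In particular $\mathcal F\ge1$.

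**(b)** We have $|D^2u|\le\Delta u\le Cf\mathcal F^{k-1}$. The first inequality follows from $\sigma_2>0$. The second follows from Newton's inequalities in the form $\sigma_{k-1}^{k-1}\ge c\,\sigma_1\sigma_k^{k-2}$.

**(c)** If $\lambda_i\le0$, then $F_i\ge\mathcal F/n$. Indeed $\sigma_{k-1}(\lambda|i)\ge\sigma_{k-1}(\lambda)$, while $\sum_j\sigma_{k-1}(\lambda|j)=(n-k+1)\sigma_{k-1}(\lambda)$.

**(d)** Let $I,J$ be sets of indices with $\lambda_i<\lambda_j$ for all $i\in I$, $j\in J$. The formula for the second derivative of a symmetric function of eigenvalues, together with concavity, gives for each fixed vector $\xi$

$$Lu_{\xi\xi}\ge f_{\xi\xi}+2\sum_{i\in I,\,j\in J}\frac{F_i-F_j}{\lambda_j-\lambda_i}\,u_{ij\xi}^2.$$

**(e)** For each $\varepsilon>0$ there is $c_\varepsilon>0$ such that $\lambda_n\le-\varepsilon|\lambda|$ implies $F_1\ge c_\varepsilon\mathcal F$.

By compactness, (e) follows if $\sigma_{k-1}(\lambda|1)>0$ whenever $\lambda\in\overline\Gamma_k$ and $\lambda_n<0$. Suppose instead that $\lambda'=(\lambda|1)$ has $\sigma_{k-1}(\lambda')=0$. Then $\sigma_k(\lambda')=\sigma_k(\lambda)\ge0$, so $\sigma_l(\lambda')\ge0$ for all $l\le k$.

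Let $j\le k-1$ be the first index with $\sigma_j(\lambda')=0$. Newton's inequality forces $\sigma_{j+1}(\lambda')=0$. The polynomial $\prod_i(t+\lambda_i')$ has only real roots, so Rolle's theorem shows that all its later coefficients vanish too. Its coefficients are then nonnegative, which contradicts the existence of the positive root $-\lambda_n$.

In the next two subsections we use the notation

$$\psi=\varphi-\alpha u,\qquad Y=Du-\psi\nu,\qquad P=Du\cdot\nu-\psi,\qquad b=D\psi-(D\nu)Du.$$

On $\partial\Omega$ we have $P=0$, and $Y$ is tangent. Differentiating $P=0$ along a tangent vector $\tau$ gives

$$D^2u(\tau,\nu)=b\cdot\tau,\qquad\text{hence}\qquad\tfrac12\partial_\nu|Y|^2=b\cdot Y\quad\text{on }\partial\Omega.\tag{7}$$

When $u$ is bounded, (a) gives, in $\Omega$,

$$\partial_iY_j=u_{ij}+O(1+|Du|),\qquad|LY|\le C(1+|Du|)\mathcal F.\tag{8}$$

### 5.2 Proof of Lemma 2.1

This is a Bernstein argument of the kind used in [4, 11]. Let $h(t)=-\frac18\log(2-t)$. On $[-1,1]$ we have $\frac1{24}\le h'\le\frac18$ and $h''=8h'^2$. Consider a maximum point of

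$$G=\log|Y|+h(u)+Kd.$$

Since $|Y-Du|\le C$, it suffices to bound $|Y|$ at this point, and we may suppose that it is large there.

By (7), a boundary maximum would give $0\le G_\nu\le C-K$. We fix $K$ so that this is impossible.

At an interior maximum, $\partial_i\log|Y|=-h'u_i-Kd_i$. Using (8), we find

$$0\ge LG\ge-2\sum F_i(h'u_i+Kd_i)^2+h''\sum F_iu_i^2-C\mathcal F\ge4h'^2\sum F_iu_i^2-C\mathcal F.$$

The first order condition also reads $\lambda_iY_i=-|Y|^2\big(h'Y_i+O(1)\big)$. Choose $i$ with $|Y_i|\ge|Y|/\sqrt n$. Since $|Y|$ is large, $\lambda_i<0$. Then $F_i\ge\mathcal F/n$ by (c), so $u_i^2\le C$. This bounds $|Y|$. $\square$

### 5.3 Proof of Lemma 2.2

Put $M=\max\{1,\max_{\partial\Omega}u_{\nu\nu}\}$. Steps 1–3 show that

$$|D^2u|\le C_1M\quad\text{on }\overline\Omega,\tag{9}$$

and Step 4 bounds $M$.

Define

$$T=b\otimes\nu+\nu\otimes b,\qquad W=D^2u-T,\qquad\Psi=\frac a2|Y|^2+A(\underline u-u),$$

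and let $\Lambda$ be the largest eigenvalue of $W$. Since $T$ is bounded, $|\Lambda-\lambda_1|\le C$.

We will choose $a\in(0,1]$, then $A\ge1$, then a third constant $R\ge1$. Until they are fixed, $c$ and $C$ do not depend on them.

Let $\bar x$ be a maximum point of $\Lambda e^\Psi$. To prove (9), it suffices to show $\Lambda(\bar x)\le CM$. We may suppose that $\Lambda(\bar x)$ exceeds any given constant depending on $a$, $A$, $R$ and the data. In particular $\bar x\notin E$, and $|D^2u|+|W|\le C\Lambda$ at $\bar x$.

**1.** *A boundary maximum.* By (7), $\nu$ is an eigenvector of $W$ on $\partial\Omega$. If its eigenvalue is $\Lambda$, then $\Lambda(\bar x)\le M+C$ and we are done.

Otherwise $\Lambda=W(\tau,\tau)$ for a unit tangent vector $\tau$. Differentiating $P=0$ twice along the boundary gives $|u_{\tau\tau\nu}|\le C\Lambda$. Also $|DT|\le C\Lambda$. Keeping $\tau$ constant and using (7), we obtain

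$$0\le\partial_\nu\big(\log W(\tau,\tau)+\Psi\big)\le C-A\theta.$$

This is false for large $A$. It is here that $\underline u$ takes the place of convexity.

**2.** *The inequality at an interior maximum.* Let $\xi$ be a unit eigenvector of $W(\bar x)$ for $\Lambda$. We keep the axes that diagonalize $D^2u(\bar x)$, and write

$$(\partial_iW)\xi=h_i\xi+Z_i,\qquad Z_i\perp\xi.$$

For $\zeta\perp\xi$, let $\mathcal R(t)$ be the Rayleigh quotient of $W(\bar x+te_i)$ at the vector $\xi+t\zeta$. Then $\mathcal R(0)=\Lambda$, $\mathcal R'(0)=h_i$ and

$$\mathcal R''(0)=\partial_{ii}W_{\xi\xi}+4Z_i\cdot\zeta+2W(\zeta,\zeta)-2\Lambda|\zeta|^2.$$

Taking $\zeta=cZ_i/\Lambda$ with $c$ small gives $\mathcal R''(0)\ge\partial_{ii}W_{\xi\xi}+c|Z_i|^2/\Lambda$.

The function $\log\mathcal R(t)+\Psi(\bar x+te_i)$ has a maximum at $t=0$. Thus $h_i=-\Lambda\Psi_i$. Summing the second order conditions with weights $F_i$, we get

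$$0\ge\frac{LW_{\xi\xi}}\Lambda+\frac c{\Lambda^2}\sum F_i|Z_i|^2-\sum F_i\Psi_i^2+L\Psi.$$

The matrix $T$ is affine in $Du$, with coefficients bounded in $C^2$. Hence

$$|\partial_iT|\le C(1+|\lambda_i|),\qquad|LT|\le C\Lambda\mathcal F.$$

By (a), $L\underline u\ge\theta\mathcal F$. By (8), $L|Y|^2\ge\mathcal Q-C\mathcal F$. We arrive at

$$0\ge\frac{Lu_{\xi\xi}}\Lambda+\frac c{\Lambda^2}\sum F_i|Z_i|^2-\sum F_i\Psi_i^2+\frac a2\mathcal Q+(A\theta-C)\mathcal F-Af.\tag{10}$$

**3.** *Absorbing the term $\sum F_i\Psi_i^2$.* Let

$$J=\{j:\lambda_j\ge\Lambda/2\},\qquad I=\{i:\ |\lambda_i|\le R\ \text{ and }\ F_j\le F_i/4\text{ for all }j\in J\}.$$

We may assume $\Lambda\ge4R$. If $i\notin I$, then either $|\lambda_i|>R$, or $F_i\le4F_j$ for some $j\in J$. In both cases $F_i\le\mathcal Q/R^2$. Since $|\Psi_i|\le C(a|\lambda_i|+A)$,

$$\sum_{i\notin I}F_i\Psi_i^2\le C(a^2+A^2R^{-2})\mathcal Q.\tag{11}$$

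Let $\xi^J$ be the projection of $\xi$ onto the coordinates in $J$. From $(\lambda_j-\Lambda)\xi_j=(T\xi)_j$ we get $|\xi-\xi^J|\le C/\Lambda$. For $i\in I$, computing $(\partial_iW)\xi\cdot\xi^J$ in two ways gives

$$h_i|\xi^J|^2+Z_i\cdot(\xi^J-\xi)=\sum_{j\in J}u_{ij\xi}\,\xi_j+O(R).$$

For large $\Lambda$, it follows that

$$h_i^2\le\frac54\sum_{j\in J}u_{ij\xi}^2+CR^2+\frac C{\Lambda^2}|Z_i|^2.$$

Also, for $i\in I$, $j\in J$ and large $\Lambda$,

$$2\,\frac{F_i-F_j}{\lambda_j-\lambda_i}\ge\frac{3F_i}{2(\Lambda+C+R)}\ge\frac{5F_i}{4\Lambda}.$$

Using (d) and $\Psi_i=-h_i/\Lambda$, we deduce

$$\sum_{i\in I}F_i\Psi_i^2\le\frac{Lu_{\xi\xi}}\Lambda+C\mathcal F+\frac C{\Lambda^4}\sum F_i|Z_i|^2.\tag{12}$$

Insert (11) and (12) into (10). For large $\Lambda$ the terms in $Z_i$ have a nonnegative sum, so

$$0\ge\Big(\frac a2-Ca^2-CA^2R^{-2}\Big)\mathcal Q+(A\theta-C)\mathcal F-Af.$$

Choose $a$ with $Ca\le1/4$. Next choose $A$ as required in Step 1 and with $A\theta\ge C+1$. Finally choose $R$ with $CA^2R^{-2}\le a/4$. Then $\mathcal F\le Af$, and (b) bounds $\Lambda(\bar x)$. This proves (9).

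**4.** *The double normal derivative.* By **(O)**, there are $K_0,c_1>0$ such that $-D^2d+2K_0\,\nu\otimes\nu-c_1I\in\Gamma_k$ in a collar of $\partial\Omega$.

Write $F^{\nu\nu}=F^{ij}\nu_i\nu_j$, and let $\omega=d-Kd^2$ with $K>K_0$. In a smaller collar, of width $d_1\le1/(4K)$, property (a) gives

$$L\omega\le-\frac{c_1}2\mathcal F-2(K-K_0)F^{\nu\nu}.$$

Since $\sum F_i\lambda_i=f$, we have $\sum F_i|\lambda_i|\le f+2\mathcal F\lambda_n^-$, where $\lambda_n^-=\max(-\lambda_n,0)$. Hence $LP\le C_2\mathcal F(1+\lambda_n^-)$. By (e) and (9), for each $\varepsilon>0$,

$$LP\le C_2\mathcal F+C_1C_2M\big(\varepsilon\mathcal F+c_\varepsilon^{-1}F^{\nu\nu}\big).$$

Take $\varepsilon=c_1/(8C_1C_2)$ and $K=K_0+C_1C_2/c_\varepsilon$, and then fix $d_1$. In the collar,

$$L\Big(P+\frac M2\omega\Big)\le\Big(C_2-\frac{c_1M}8\Big)\mathcal F.$$

Suppose that $M$ is large. Then the right-hand side is negative. Since $P$ is bounded, we also have $P+\frac M2\omega\ge0$ on the inner boundary of the collar. This function vanishes on $\partial\Omega$, so it is nonnegative in the collar and its outward derivative on $\partial\Omega$ is nonpositive.

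Thus $u_{\nu\nu}\le M/2+C$ on $\partial\Omega$, which gives $M\le2C$. $\square$

### 5.4 Proof of Lemma 3.1

Put $g=\frac12\min f$. By **(R2)**, there is a smooth admissible $v$ with $F(D^2v)=g$ in $B_1$ and $v=u$ on $\partial B_1$. It lies between $u$ and the harmonic function with the same boundary values. Thus $z=v-u$ satisfies

$$0\le z\le C(1-|x|)^{1/2}.\tag{13}$$

By **(R3)**, $Dv$ is bounded on each smaller ball. We will show that $z(0)$ has a positive lower bound. All constants below depend only on the quantities listed in the lemma.

**1.** *Separation on one ball.* Let $N(S)=(\operatorname{tr}S)I-S$. It is positive definite for $S\in\Gamma_2$, and it is divergence free when $S$ is a Hessian. We have

$$f^2-g^2=-\tfrac12N(D^2u+D^2v):D^2z.$$

Multiply by a fixed nonnegative, nonzero function in $C_c^\infty(B_{1/8})$ and integrate by parts twice. This gives

$$c\le C\Big(\sup_{B_{1/8}}z\Big)\int_{B_{1/8}}\Delta(u+v)\le C\sup_{B_{1/8}}z.$$

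Since $Dz$ is bounded in $B_{3/4}$, there are constants $\delta>0$ and $r\in(0,1/8)$, and a point $y\in\overline B_{1/8}$, such that $z\ge\delta$ on $\overline B_r(y)$.

**2.** *A barrier.* Let $\mathcal L=N(D^2v):D^2$. By (a),

$$\mathcal Lv=2g^2,\qquad\mathcal Lv_j=0,\qquad\mathcal Lz\le2g(g-f)\le-2g^2.$$

Write $X=x-y$. On the annulus $r\le|X|\le1/2$, set

$$\phi=-\tfrac12|X|^2+a(X\cdot Dv-v)+9na^2|Dv|^2.$$

Choose $a\in(0,1]$ so small that $|\phi+\frac12|X|^2|\le\frac1{32}$ and $18na|Dv|\le r/(2\sqrt n)$ there.

At a given point, diagonalize $D^2v$, with eigenvalues $\lambda_j$, and put $N_j=\Delta v-\lambda_j$. Then

$$\mathcal L\phi\ge-(n-1)\Delta v+18na^2\sum N_j\lambda_j^2.$$

Pick $i$ with $|X_i|\ge r/\sqrt n$. By the choice of $a$,

$$\phi_i=X_i(\vartheta a\lambda_i-1)\quad\text{for some }\vartheta\in[\tfrac12,\tfrac32].$$

Suppose first that $\Delta v\ge8/a$. There are three cases.

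- If $\lambda_i\le1/(3a)$, then $N_i\ge\Delta v/2$ and $|\phi_i|\ge|X_i|/2$. So $N_i\phi_i^2\ge c\,\Delta v$.
- If $1/(3a)\le\lambda_i\le4/a$, then $N_i\ge\Delta v/2$ and $18na^2N_i\lambda_i^2\ge n\Delta v$. So $\mathcal L\phi\ge0$.
- If $\lambda_i\ge4/a$, then $|\phi_i|\ge a|X_i|\lambda_i/4$. Moreover $N_i\lambda_i^2\ge c\,\Delta v$. This is clear when $\lambda_i\le\Delta v/2$. Otherwise it follows from $N_i\Delta v\ge g^2$, which is proved as in (6). Again $N_i\phi_i^2\ge c\,\Delta v$.

For a large constant $A$, we therefore have

$$\mathcal Le^{A\phi}=Ae^{A\phi}\Big(\mathcal L\phi+A\sum N_j\phi_j^2\Big)\ge0$$

wherever $\Delta v\ge8/a$. At the other points, $\mathcal Le^{A\phi}\ge-C$.

**3.** *Conclusion.* On $|X|=1/2$ we have $\phi\le-3/32$. For a small constant $\eta>0$, the maximum principle gives

$$z\ge\eta\big(e^{A\phi}-e^{-3A/32}\big)\quad\text{in the annulus}.$$

The origin lies either in $\overline B_r(y)$, or in the annulus at a point where $\phi\ge-2/32$. In both cases $z(0)\ge2\delta_1$ for a constant $\delta_1>0$.

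Let $U$ be the component of $\{z>\delta_1\}$ containing the origin. By (13), $U$ stays a definite distance from $\partial B_1$, so $Dv$ is bounded on $U$. Applying **(R4)** with $w=v-\delta_1$ gives $\delta_1^4|D^2u(0)|\le C$. $\square$

### 5.5 The results quoted from the literature

Besides linear elliptic theory and the standard algebra of $\Gamma_k$ (see [2]), we have used four results.

**(R1)** (Lieberman & Trudinger [9].) Consider smooth admissible solutions of (5) with $\alpha$ fixed, $\mu$ bounded, $f$ and $\varphi$ bounded in every $C^m$, and $f$ bounded below by a positive constant. If they are bounded in $C^2(\overline\Omega)$, then they are bounded in $C^{2,\beta}(\overline\Omega)$ for some $\beta>0$. Indeed their Hessians stay in a compact subset of $\Gamma_k$, where $F$ is concave and uniformly elliptic. Schauder theory then bounds them in every $C^m(\overline\Omega)$.

**(R2)** (Caffarelli, Nirenberg & Spruck [2].) In a ball, the Dirichlet problem for (1) with smooth data and $f>0$ has an admissible solution, smooth up to the boundary.

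**(R3)** (Trudinger [18]; Chou & Wang [4].) If $v$ is smooth and admissible in $B_1$ and $F(D^2v)$ is a constant $g$, then for $\rho<1$ the quantity $\sup_{B_\rho}|Dv|$ is bounded in terms of $n$, $k$, $\rho$, $g$ and $\sup|v|$.

**(R4)** (Chou & Wang [4].) Let $u$ be a smooth admissible solution of (1) in a bounded domain $U$, with $f>0$. Let $w$ be admissible, with $w>u$ in $U$ and $w=u$ on $\partial U$. Then $(w-u)^4|D^2u|\le C$ in $U$. The constant depends only on $n$, $k$ and upper bounds for $\operatorname{diam}U$, $\|u\|_{C^1}$, $\|w\|_{C^1}$, $\|f\|_{C^2}$ and $1/\inf f$.
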